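\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\MU}{\mathrm{MU}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\nm}{nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
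\newtheorem{thm}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{On nilpotence for normed motivic spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F42, 55P43, 55P91, 19A22}

\begin{abstract}
Normed motivic spectra are motivic ring spectra with multiplicative transfers along finite \'etale maps. Bachmann and Hahn showed that motivic homology detects the vanishing of normed algebras over the algebraic cobordism spectrum $\MGL$. In topology, the nilpotence theorem passes from algebras over cobordism to arbitrary ring spectra, but its motivic analogue is false.

We prove that it becomes true in the presence of norms: away from the residue characteristics of the base, a normed motivic spectrum $E$ with $\MGL\wedge E=0$ is zero. This gives the motivic form of May's nilpotence conjecture for all normed spectra.

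The proof adapts the ghost construction for Tambara functors. We show that the norm along a Kummer cover, taken modulo transfers, is a Frobenius twist. We combine this with a vanishing theorem for transfers in torsion Tambara functors and a detection theorem for the automorphism group of the additive formal group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The nilpotence theorem of Devinatz, Hopkins, and Smith implies that a ring spectrum with no complex bordism is zero \cite{DHS}. May conjectured that ordinary homology already suffices for rings with power operations. Mathew, Naumann, and Noel proved this by combining power operations with the nilpotence theorem \cite{MNN}.

Both statements fail in motivic homotopy theory. The Hopf map $\eta$ is not nilpotent, but it is zero in $\MGL$. Hence $\one[\eta^{-1}]$ is a nonzero $E_\infty$-ring with no algebraic bordism and no motivic homology. There are further ``exotic'' periodicities of this kind, such as the one found by Andrews \cite{And}.

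Motivic rings can carry more structure than an $E_\infty$-multiplication. Bachmann and Hoyois introduced \emph{normed spectra}, whose cohomology rings form Tambara functors for finite \'etale covers \cite{BHo}. The sphere, $\MGL$, and the motivic cohomology spectrum $H\Z$ are examples. Bachmann and Hahn proved the power operation half of May's conjecture in this setting: if $E$ is normed and $H\Z\wedge E=0$, then $\MGL\wedge E=0$, away from the residue characteristics \cite{BHa}. It is also known that inverting $\eta$ is incompatible with norms \cite[Sec.~12]{BHo}. To our knowledge it has remained open whether a normed spectrum with $\MGL\wedge E=0$ must vanish. Our first theorem says that it must.

\begin{letterthm}[Nilpotence for normed spectra, Section~\ref{sec:proof}]\label{thm:A}
Let $E$ be a normed spectrum over a quasi-compact, quasi-separated scheme $S$. Suppose that every prime number is invertible on $S$ or in $\pi_{0,0}E$. If $\MGL\wedge E=0$, then $E=0$.
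\end{letterthm}

The condition on primes is empty in characteristic zero, and it is the usual one of inverting the residue characteristics otherwise. We make no claim at those primes. No cellularity, connectivity, or finiteness is required of $E$. Together with the theorem of Bachmann and Hahn, Theorem~\ref{thm:A} gives the following.

\begin{letterthm}[Motivic May nilpotence, Section~\ref{sec:consequences}]\label{thm:B}
Let $E$ be a normed spectrum over a Noetherian scheme $S$ of finite dimension. Suppose that every prime number is invertible on $S$ or in $\pi_{0,0}E$. If $H\Z\wedge E=0$, then $E=0$.
\end{letterthm}

\begin{remark}
In topology these theorems are often stated for elements. That form cannot hold here, since the sphere is normed and $\eta$ is not nilpotent. What holds instead is that an exotic periodicity operator cannot become invertible in a nonzero normed spectrum (Corollary~\ref{cor:exotic}).
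\end{remark}

\subsection{Methods}

Our starting point is the \emph{ghost} of a $C_p$-Tambara functor, due to Chan, Mehrle, Quigley, Spitz, and Van Niel \cite[Sec.~7]{CMQSV}. It separates a Tambara functor into its underlying ring and its geometric fixed points, the quotient by transfers. The norm becomes a ring map from the first to the second, so the ghost can be studied by ordinary algebra. In particular, a prime of the geometric fixed points pulls back along the norm to a prime of the underlying ring.

We apply this idea to the norm \emph{functor} of the cover $t\mapsto t^{p^m}$ of $\Gm$. Modulo transfers this functor is exact, and we can compute it on bordism.

\begin{letterthm}[The norm is Frobenius, Proposition~\ref{prop:Zvanishes} and Theorem~\ref{thm:frobenius}]\label{thm:C}
Let $\one\to X$ be a map of motivic spectra over $\C$, where $X$ has finitely many cells, all of the form $S^{2j,j}$. For every $m\geq1$, the ghost of the norm gives a map $\one\to Z_m(X)$ with the following properties.
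\begin{enumerate}[(a)]
\item If $E$ is normed and $\one\to X\wedge E$ is null, then $\one\to Z_m(X)\wedge E$ is null.
\item The comodule $\MGL_{2*,*}Z_m(X)$ is the $m$-th Frobenius twist of $(\MGL_{2*,*}X)/p$.
\end{enumerate}
\end{letterthm}

The topological nilpotence theorem, together with work of Gheorghe--Wang--Xu \cite{GWX} and Pstr\k{a}gowski \cite{Pst}, moves our problem to the stable category of comodules over $\MU_*\MU/p$. There we argue one height at a time. Finite heights are excluded by Kuhn's Tate vanishing theorem and a fact about Tambara ideals.

\begin{letterthm}[Vanishing of transfers, Theorem~\ref{thm:transfer}]\label{thm:D}
Let $c\geq 1$ and let $d$ be sufficiently large in terms of $c$. In every $\Sigma_d$-Tambara functor in which $c=0$, we have $\tr_e^{\Sigma_d}(1)=0$.
\end{letterthm}

At infinite height, comodules are representations of the group scheme $\U$ of strict automorphisms of the additive formal group. The next theorem provides a subgroup which detects a given ring and acts trivially on high Frobenius twists. This is incompatible with the vanishing supplied by Theorem~\ref{thm:C}.

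\begin{letterthm}[Infinitesimal detection, Theorem~\ref{thm:infinitesimal}]\label{thm:E}
Let $Q$ be a nonzero ring in the stable category of representations of $\U$, and let $V$ be a finite-dimensional representation. After a field extension, $Q$ has nonzero restriction to a subgroup of $\U$ which acts on $V$ through an infinitesimal quotient.
\end{letterthm}

Several ingredients have precedents. Killing a cover by means of its \v{C}ech nerve is the device behind Vishik's isotropic motives \cite{Vis}. Our models for wreath products follow Totaro \cite{Tot}, and are instances of the motivic extended powers of \cite{BEH}. Carmeli, Schlank, and Yanovski derived May's conjecture in topology from Tate vanishing \cite{CSY}. At $p=2$, Theorem~\ref{thm:E} is close to Palmieri's detection theorem for the Steenrod algebra \cite{Pal}. Our proof of it uses a vanishing line, as he does, and Serre's argument with Steenrod operations \cite{Ser} in the form developed by Suslin, Friedlander, and Bendel \cite{SFB}.

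\subsection{Notation}

We write $\one$ for the unit of a monoidal category and $T=S^{2,1}$. A motivic spectrum is \emph{cellular} if it lies in the localizing subcategory generated by the $T^j$, $j\in\Z$. It is \emph{finite cellular} if it is also compact, and \emph{pure} if it has a finite filtration with quotients of the form $T^j$. Ring spectra are commutative. We fix a prime $p$. The letter $\cO$ denotes either $\C$, or the Witt ring $W(\overline{\F}_q)$ for a prime $q\neq p$ with a chosen embedding into $\C$. In both cases we identify $\mu_{p^m}$ with $C_{p^m}$.

\section{Normed Spectra and Comodules}

This section collects the results that we quote, and explains how a null map of motivic spectra gives a null map of comodules.

\subsection{Norms}

Every finite \'etale map $f\colon U'\to U$ has a norm functor $f_\otimes\colon\SH(U')\to\SH(U)$. We use the following facts from \cite[Secs.~3--5, 7, 16]{BHo}.

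\begin{enumerate}[(N1)]
\item The functor $f_\otimes$ is symmetric monoidal, preserves sifted colimits, and commutes with base change. For a trivial cover it is the smash product. It extends Weil restriction of smooth quasi-projective schemes and sends $S^V$ to $S^{f_*V}$. If $f$ is surjective, then $f_\otimes 0=0$.
\item For $f$ surjective, $f_\otimes(M\vee M')\simeq f_\otimes M\vee f_\otimes M'\vee h_\sharp M''$ for some $M''$. Here $h$ is the finite \'etale cover of $U$ parametrizing nonempty proper subsets of the fibers of $f$.
\item A normed spectrum over $S$ is a ring spectrum $E$ with coherent ring maps $\mu_f\colon f_\otimes E_{U'}\to E_U$ for $U$ smooth over $S$. Normed spectra are preserved by pushforward and by pro-smooth pullback, and their coproduct is the smash product. The spectrum $\MGL$ is normed.
\item If $E$ is normed and $P$ is a $G$-torsor over a smooth quasi-projective $S$-scheme, then $G/H\mapsto E^{0,0}(P/H)$ is a $G$-Tambara functor. Its transfers come from the equivalence $f_\sharp\simeq f_*$.
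\end{enumerate}

\begin{definition}
A \emph{pointed spectrum} is a spectrum $Z$ with a map $\one\to Z$. Its point \emph{vanishes in} a ring spectrum $E$ if the induced map $\one\to Z\wedge E$ is null.
\end{definition}

Let $E^{\mathrm{cell}}\to E$ be the cellularization of $E$, which is a ring map. For cellular $Z$ we have $Z\wedge E^{\mathrm{cell}}\simeq(Z\wedge E)^{\mathrm{cell}}$, because both sides preserve colimits in $Z$ and agree on spheres. Thus the point of a cellular spectrum vanishes in $E$ if and only if it vanishes in $E^{\mathrm{cell}}$.

\subsection{Comodules}

In this subsection we work over $\C$. Put $L=\MU_{2*}$ and $\Gamma=\MU_{2*}\MU$. Then $\MGL_{2*,*}=L$ and $\MGL_{2*,*}\MGL=\Gamma$, and $\MGL^{2j+i,j}(Y)=0$ for $Y$ smooth and $i>0$ \cite{Hoy}. Hence $\MGL_{2*,*}Z$ is a $\Gamma$-comodule for every $Z$.

\begin{definition}
A finite cellular spectrum $Z$ is \emph{connective} if $\MGL_{2*+i,*}Z=0$ for $i<0$. A cellular spectrum is \emph{connective} if it is a filtered colimit of finite connective ones.
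\end{definition}

Connective spectra form the nonnegative part of a compactly generated $t$-structure, so they are closed under colimits and extensions. The spheres $T^j$ and $S^{-1,-1}$ are connective.

Let $\cA^c$ be the thick subcategory of the derived category of graded $\Gamma/p$-comodules generated by the grading shifts $\one(j)$ of $\one=L/p$. Let $\cA=\operatorname{Ind}(\cA^c)$.

\begin{thm}[\cite{GWX,Pst,DI}]\label{thm:omega}
There is a symmetric monoidal, colimit-preserving functor $\omega\colon\SH(\C)^{\mathrm{cell}}\to\cA$ with the following properties.
\begin{enumerate}[(a)]
\item If $Z$ is finite and connective, then $\omega Z$ has no homology in negative degrees, and $H_0(\omega Z)=(\MGL_{2*,*}Z)/p$ naturally in $Z$.
\item If $\omega Z$ and the Betti realization of $Z$ both vanish, then $Z/p=0$.
\end{enumerate}
\end{thm}

Here $\omega$ is reduction modulo $(p,\tau)$. After $p$-completion, cellular modules over $\one/\tau$ form the stable category of $\Gamma$-comodules, with homology computed by $\MGL$, and inverting $\tau$ gives Betti realization.

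Let $I_n=(p,v_1,\dots,v_{n-1})\subset L$. The comodule algebra $L/I_n$ is a ring in $\cA^c$, and $L/I_{n+1}$ is the cofiber of its self-map $v_n$.

Let $\U$ be the group scheme over $\F_p$ of power series $x+\sum_{i\geq1}a_ix^{p^i}$ under composition. For an affine group scheme $H$ over a field, put $\cD(H)=\operatorname{Ind}D^b(\operatorname{rep}H)$, where $\operatorname{rep}H$ consists of the finite-dimensional representations. Base change to the additive formal group law gives a symmetric monoidal, colimit-preserving functor $\cA\to\cD(\U)$, which we write as $M\mapsto\overline M$.

\begin{lemma}\label{lem:infinite}
Let $Q$ be a ring in $\cA$. If $\overline Q=0$, then $Q\otimes L/I_n=0$ for some $n$.
\end{lemma}

\begin{proof}
A formal group law with zero $p$-series is strictly isomorphic to the additive law. Change of rings therefore gives
\[
\Hom(\one,\overline M)\cong\bigoplus_j\colim_n\Hom(\one(j),M\otimes L/I_n)
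\]
for compact $M$, and hence for all $M$. So the unit of some $Q\otimes L/I_n$ is null.
\end{proof}

\begin{lemma}\label{lem:principle}
Let $R$ be a cellular ring spectrum, and let $Z$ be a pointed connective spectrum whose point vanishes in $R$. Let $M$ be a comodule in $\cA^c$, and let $x\in M$ be the image of the point under a comodule map $\MGL_{2*,*}Z\to M$. Then $x\otimes1\colon\one\to M\otimes\omega R$ is null.
\end{lemma}

\begin{proof}
Since $\one$ is compact, we may assume that $Z$ is finite. By Theorem~\ref{thm:omega}(a), $x$ factors as $\one\to\omega Z\to H_0(\omega Z)\to M$. The map $\one\to\omega Z\otimes\omega R$ is null by hypothesis.
\end{proof}

\section{The Ghost of a Norm}

The norm of a Tambara functor is additive modulo transfers. In this section we record the corresponding statement for norm functors and use it twice: first to build cellular classifying spaces, and then to realize Frobenius.

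\subsection{Geometric Fixed Points}

Let $f\colon U'\to U$ be a $C_{p^m}$-torsor with $m\geq1$, and let $g\colon U_1\to U$ be the intermediate cover of degree $p$. Let $C$ be the realization of the \v{C}ech nerve of $g$, and define $\widetilde C$ by the cofiber sequence
\begin{equation}\label{eq:isotropy}
\Sigma^\infty C_+\to\one_U\to\widetilde C.
\end{equation}
Since $g^*\widetilde C=0$, we have $\widetilde C\wedge g_\sharp M=0$ for all $M$. In particular $\widetilde C$ is an idempotent ring.

\begin{definition}
The \emph{geometric fixed points} of $M\in\SH(U)$ are $\Phi M=\widetilde C\wedge M$.
\end{definition}

The pair $(f^*,\Phi)$ for $m=1$ plays the role of the ghost map of \cite{CMQSV}.

\begin{lemma}\label{lem:exact}
The functor $\Phi f_\otimes$ from $\SH(U')$ to $\widetilde C$-modules is symmetric monoidal and preserves all colimits.
\end{lemma}

\begin{proof}
By (N1) it is symmetric monoidal and preserves $0$ and sifted colimits. A nonempty proper subset of $C_{p^m}$ has a proper stabilizer, so the cover $h$ in (N2) factors through $g$. Therefore $\Phi h_\sharp=0$, and $\Phi f_\otimes$ preserves finite sums.
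\end{proof}

\subsection{Wreath Products}

We work over $\cO$. Put $G_0=e$ and $G_a=G_{a-1}\wr C_p$, so that $G_a$ is a Sylow $p$-subgroup of $\Sigma_{p^a}$. Let $C_p$ act on $\A^i\setminus0$ by scalars. Define free $G_a$-schemes and their quotients by
\[
P_{0,i}=\Spec\cO,\qquad P_{a,i}=(\A^i\setminus0)\times P_{a-1,i}^{\,p},\qquad Y_{a,i}=P_{a,i}/G_a.
\]
The connectivity of $P_{a,i}(\C)$ tends to infinity with $i$, so $\colim_iY_{a,i}(\C)\simeq BG_a$.

\begin{proposition}\label{prop:cellular}
The spectrum $\Sigma^\infty(Y_{a,i})_+$ is finite cellular.
\end{proposition}

\begin{proof}
It is compact, so we need only show that it is cellular. Let $f\colon U'=\A^i\setminus0\to U=U'/C_p$, and let $\pi\colon U\to\Spec\cO$ be the projection. The scheme $Y_{a,i}$ is the Weil restriction of $Y_{a-1,i}\times U'$ along $f$. By induction, it suffices to show that $X\mapsto\pi_\sharp f_\otimes X_{U'}$ preserves cellular spectra. We smash with \eqref{eq:isotropy} and treat the two outer terms.

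The spectrum $\pi_\sharp(C_+\wedge f_\otimes X_{U'})$ is a colimit of sums of copies of $U'_+\wedge X^{\wedge p}$, so it is cellular when $X$ is. The functor $X\mapsto\pi_\sharp\Phi f_\otimes X_{U'}$ preserves colimits by Lemma~\ref{lem:exact}, so for this term we may take $X=T^j$. By the first step it is then enough that $\pi_\sharp f_\otimes T^j$ is cellular. This is the Thom spectrum of a virtual sum of line bundles on $U$. The position of the last nonzero coordinate stratifies $U$ by the schemes $\A^s\times\Gm$, $0\le s<i$. These line bundles and the normal bundles are trivial on the strata, and homotopy purity finishes the proof.
\end{proof}

\begin{definition}
Let $D_{a,i}$ be the dual of $\Sigma^\infty(Y_{a,i})_+$, pointed by the class $\tr_e^{G_a}(1)\in\one^{0,0}(Y_{a,i})$.
\end{definition}

Over $\C$, the spectrum $D_{a,i}$ is connective because $Y_{a,i}$ is smooth.

\subsection{The Norm is Frobenius}

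Now let $U=\Gm$ with projection $\pi\colon U\to\Spec\cO$, and let $f\colon U\to U$ be the map $t\mapsto t^{p^m}$. The bundle $f_*\cO_U$ is trivial, so $f_\otimes T^j\simeq T^{jp^m}$.

\begin{definition}
For a pure spectrum $X$ over $\cO$, put
\[
Z_m(X)=\pi_*\Phi f_\otimes\pi^*X,\qquad B=Z_m(\one)=\pi_*\widetilde C.
\]
Then $Z_m(X)$ is a module over the ring $B$, and a point of $X$ gives a point of $Z_m(X)$.
\end{definition}

\begin{lemma}\label{lem:Z}
The spectrum $Z_m(X)$ is cellular, and its formation commutes with base change to $\C$, where it is connective. For every $E\in\SH(\cO)$ we have $Z_m(X)\wedge E\simeq\pi_*(\Phi f_\otimes\pi^*X\wedge\pi^*E)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:exact}, $\Phi f_\otimes\pi^*X$ has a finite filtration with quotients $T^{jp^m}\wedge\widetilde C$. Each term of the \v{C}ech nerve is a disjoint union of copies of $U_1$. So $\Phi f_\otimes\pi^*X$ is built by colimits and extensions from the objects $T^j$ and $g_\sharp T^j\simeq g_*T^j$. The functor $\pi_*$ preserves colimits, and it suffices to check the claims on these objects. Both $U$ and $U_1$ are copies of $\Gm$, so the claims follow from the natural splitting $\pi_*\pi^*E\simeq E\vee(S^{-1,-1}\wedge E)$.
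\end{proof}

\begin{proposition}\label{prop:Zvanishes}
Let $E$ be a normed spectrum over $\cO$. If the point of a pure spectrum $X$ vanishes in $E$, then so does the point of $Z_m(X)$.
\end{proposition}

\begin{proof}
Since $f_\otimes0=0$, the norm of a null map is null. Hence the composite
\[
\one_U\to f_\otimes\pi^*X\wedge f_\otimes\pi^*E\xrightarrow{1\wedge\mu_f}f_\otimes\pi^*X\wedge\pi^*E\to\Phi f_\otimes\pi^*X\wedge\pi^*E
\]
is null. As $\mu_f$ is unital, Lemma~\ref{lem:Z} identifies its adjoint with the map $\one\to Z_m(X)\wedge E$.
\end{proof}

\begin{thm}\label{thm:frobenius}
Let $X$ be a pure spectrum over $\C$. Then $\MGL_{2*,*}X$ has an $L$-basis $x_1,\dots,x_r$, and there is an additive map $\nm\colon\MGL_{2*,*}X\to\MGL_{2*,*}Z_m(X)$, natural in $X$, with the following properties.
\begin{enumerate}[(a)]
\item $\nm(ax)=a^{p^m}\nm(x)$ for $a\in L$.
\item The elements $\nm(x_k)$ form a basis of $\MGL_{2*,*}Z_m(X)$ over $L/p$.
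\item If the coaction sends $x_k$ to $\sum_l\gamma_{kl}\otimes x_l$, then it sends $\nm(x_k)$ to $\sum_l\gamma_{kl}^{p^m}\otimes\nm(x_l)$.
\end{enumerate}
If $X$ is pointed, then $\nm$ sends the point of $X$ to the point of $Z_m(X)$.
\end{thm}

\begin{proof}
Let $A$ be one of the normed spectra $\MGL$ and $\MGL\wedge\MGL$. Given $x\colon T^j\to A\wedge X$, apply $\Phi f_\otimes\pi^*$ and compose with $\mu_f$. By adjunction and Lemma~\ref{lem:Z}, this gives a map
\[
\nm(x)\colon T^{jp^m}\to A\wedge Z_m(X).
\]
Since $A$ is oriented, the chosen trivialization of $f_*\cO_U$ does not matter. By Lemma~\ref{lem:exact}, $\nm$ is additive, multiplicative, and unital. It is natural in $X$ and for both maps of normed spectra $\MGL\to\MGL\wedge\MGL$.

We first take $X=\one$. We have $A_{2*+i,*}=0$ for $i<0$. Hence restriction to $1\in\Gm$ identifies $A^{-2*,-*}(\Gm)$ with $A_{2*,*}$. Over the point $1$ the covers $g$ and $f$ are trivial. Under this identification, the transfer along $g$ is therefore multiplication by $p$, and the norm along $f$ is $a\mapsto a^{p^m}$. In the skeletal filtration of $B$, every quotient after the cofiber of $\pi_*g_\sharp\one\to\pi_*\one$ is at least a double suspension of a connective spectrum. So $A_{2*,*}B$ is the cokernel of the transfer. We conclude that
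\[
A_{2*,*}B=A_{2*,*}/p\qquad\text{and}\qquad\nm(a)=a^{p^m}.
\]
This proves (a).

Now let $X_1\to\dots\to X_r=X$ be a filtration with quotients $T^{j_k}$. Since $\MGL_{2*-1,*}X_{k-1}=0$, the generator of the $k$-th quotient lifts to a class $x_k\in\MGL_{2j_k,j_k}X_k$, and these classes form a basis. By exactness, $\MGL\wedge Z_m(X)$ is filtered by $(\MGL\wedge B)$-modules with quotients $T^{j_kp^m}\wedge\MGL\wedge B$. By naturality, $\nm(x_k)$ lifts the generator of the $k$-th quotient. So this filtration splits, which proves (b).

Finally, the coaction is induced by one of the two maps $\MGL\to\MGL\wedge\MGL$, and the elements $1\otimes x_l$ are the images of the $x_l$ under the other. Applying $\nm$ for $A=\MGL\wedge\MGL$ to the formula for the coaction gives (c).
\end{proof}

\begin{example}
Let $p=2$ and let $X$ be the cofiber of $\eta$. Its bordism modulo $2$ is the extension of two cyclic comodules represented by $t_1$ in the cobar complex. The bordism of $Z_m(X)$ is the extension represented by $t_1^{2^m}$.
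\end{example}

\section{Transfers in Torsion Tambara Functors}

In this section we show that torsion in a normed spectrum forces a transfer to vanish, and that this rules out every finite height.

\subsection{An Ideal of the Burnside Tambara Functor}

For $G=C_2$, the formula $\nm(2)=2+\tr(1)$ shows that $2=0$ implies $\tr(1)=0$. For a general integer we need a larger group.

\begin{thm}\label{thm:transfer}
Let $c\geq1$. For all sufficiently large $d$, the ideal of the Burnside $\Sigma_d$-Tambara functor generated by $c\in A(\Sigma_d)$ contains $[\Sigma_d/e]=\tr_e^{\Sigma_d}(1)$.
\end{thm}

\begin{proof}
Give $h_i$ weight $i$ in $\Z[h_1,h_2,\dots]$, and define $g_j$ by
\[
(1+h_1t+h_2t^2+\cdots)^c=1+g_1t+g_2t^2+\cdots.
\]
Over a field, a power series which is a root of unity is constant. So every prime ideal containing all the $g_j$ contains $h_1$. It follows that $h_1^d\in(g_1,g_2,\dots)$ for large $d$. By homogeneity, $h_1^d$ is an integer combination of elements $g_jh_\lambda$, where $j\geq1$, $\lambda$ is a partition of $d-j$, and $h_\lambda=\prod_ih_{\lambda_i}$.

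Send each monomial $h_\nu$ of weight $d$ to $[\Sigma_d/\Sigma_\nu]$, where $\Sigma_\nu$ is the Young subgroup, and extend additively. Then $h_1^d$ goes to $[\Sigma_d/e]$. The monomials of $g_j$, counted with multiplicity, correspond to the $\Sigma_j$-orbits on the set of maps $\{1,\dots,j\}\to\{1,\dots,c\}$. Hence $g_jh_\lambda$ goes to
\[
\tr_{\Sigma_j\times\Sigma_\lambda}^{\Sigma_d}\ \nm_{\Sigma_{j-1}\times\Sigma_\lambda}^{\Sigma_j\times\Sigma_\lambda}(c),
\]
which lies in the ideal generated by $c$.
\end{proof}

\begin{corollary}\label{cor:Dvanishes}
Let $E$ be a normed spectrum over $\cO$ with $c=0$ in $\pi_{0,0}E$ for some $c\geq 1$. There is an $a$ such that the point of $D_{a,i}$ vanishes in $E_{(p)}$ for all $i$.
\end{corollary}

\begin{proof}
Take $d=p^a$ as in Theorem~\ref{thm:transfer}, and apply (N4) to the $\Sigma_d$-torsor induced from $P_{a,i}$. As a cover of $Y_{a,i}$, it is a disjoint union of $[\Sigma_d:G_a]$ copies of $P_{a,i}$. So $[\Sigma_d:G_a]\tr_e^{G_a}(1)=0$ in $E^{0,0}(Y_{a,i})$. This index is prime to $p$.
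\end{proof}

\subsection{Finite Heights}

We use two results from topology. For each $n\geq1$ there is a generalized Moore spectrum $F$ of type $n$, with $\MU_*F=\MU_*/J$ for an invariant ideal $J\subseteq I_n$, and with a self-map $v$ inducing a power of $v_n$ \cite{HS}. For every finite group $G$, the transfer $\Sigma^\infty BG_+\to\mathbb S$ has a section after localization at the telescope $v^{-1}F$. This is a consequence of Tate vanishing \cite{Kuh}, which identifies the localized transfer with restriction to the base point of $BG$.

\begin{proposition}\label{prop:finite}
Let $R$ be a cellular ring spectrum over $\C$. Suppose that, for some $a$, the point of $D_{a,i}$ vanishes in $R$ for all $i$. If $\overline{\omega R}=0$, then $\omega R=0$.
\end{proposition}

\begin{proof}
Fix $n\geq1$. The bottom cell of $v^{-1}F$ lifts along the transfer to $(BG_a)_+\wedge v^{-1}F$. By compactness, a power of $v$ applied to the bottom cell lifts to a shift of $Y_{a,i}(\C)_+\wedge F$ for some $i$. By duality, we get a map from the Betti realization of $D_{a,i}$ to a shift of $F$. It induces a comodule map
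\[
\MGL_{2*,*}D_{a,i}\to\MU^{-2*}(Y_{a,i}(\C))\to(L/I_n)(j)
\]
for some $j$, which sends the point to a power $v_n^N$. By Lemma~\ref{lem:principle}, $v_n^N$ annihilates the unit of $\omega R\otimes L/I_n$.

Suppose that $\omega R\otimes L/I_{n+1}=0$. Then $v_n$ acts invertibly on $\omega R\otimes L/I_n$, so this ring is zero as well. By Lemma~\ref{lem:infinite} and descending induction, $\omega R=\omega R\otimes L/I_1=0$.
\end{proof}

\section{Detection on Infinitesimal Subgroups}

This section is purely algebraic. Throughout, $\Omega$ is an algebraically closed field of characteristic $p$. A \emph{ring} in $\cD(H)$ is an object with a unital multiplication up to homotopy. The cohomology $H^*(H)=H^*(H,\Omega)$ acts on every object of $\cD(H)$.

\subsection{Homomorphisms to the Additive Group}

We recall the cohomology of $\Ga$ and its Steenrod operations from \cite[Sec.~1]{SFB}. For odd $p$,
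\[
H^*(\Ga)=\Lambda(y_0,y_1,\dots)\otimes\Omega[b_0,b_1,\dots],
\]
where $y_i$ has degree $1$ and $\Gm$-weight $p^i$, and $b_i$ has degree $2$ and weight $p^{i+1}$. For $p=2$ the cohomology is $\Omega[y_0,y_1,\dots]$, and we put $b_i=y_i^2$.

A class $u\in H^1(H)$ is a homomorphism $H\to\Ga$. Let $Fu$ be its composite with Frobenius, and put $b(u)=u^*b_0$, so that $u^*b_j=b(F^ju)$. Both $F$ and $b$ are additive, and they are semilinear for the $p$-th power map on $\Omega$.

\begin{lemma}\label{lem:kernel}
Let $Q$ be a ring in $\cD(H)$, and let $w\colon H\to\Ga$ be a homomorphism. Suppose that the localizing tensor ideal generated by $Q$ contains an object $Y\neq0$ on which every $b(F^jw)$, $j\geq0$, acts nilpotently. Then $Q|_{\ker w}\neq0$.
\end{lemma}

\begin{proof}
Suppose that $Q|_{\ker w}=0$, and let $H'\subseteq\Ga$ be the image of $w$. By Shapiro's lemma and the projection formula, $Q\otimes\Omega[H']=0$. Here the coordinate ring is regarded as the colimit of its finite-dimensional subrepresentations. The $H'$-module $\Omega[\Ga]$ is injective, so $\one\to\Omega[\Ga]$ factors through $\Omega[H']$. By compactness, $\one\to w^*M\otimes Q$ is null, where $M\subset\Omega[\Ga]$ is the space of polynomials of degree at most $d$, for some $d$.

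Let $\alpha\colon(M/\one)[-1]\to\one$ be the fiber of $\one\to M$ in $\cD(\Ga)$. The unit of $Q$ lifts along $w^*\alpha\otimes Q$, so this map has a section. Hence $w^*\alpha^{\otimes N}\otimes Q$ has a section for every $N$.

Choose $j$ with $p^{j+1}>d$, and put $K=\cone(b_0)\otimes\dots\otimes\cone(b_j)$. The objects $M$ and $K$ and the map $\alpha$ are $\Gm$-equivariant. In degree $s$, the group $H^*(\Ga,K)=H^*(\Ga)/(b_0,\dots,b_j)$ has weights at least $(s-j-1)p^{j+1}$. So $H^s(\Ga,K\otimes K^\vee)$ has weights at least $sp^{j+1}-\kappa$, with $\kappa$ independent of $s$. The map $\alpha^{\otimes N}\otimes K$ lies in a group filtered by subquotients of the parts of $H^N(\Ga,K\otimes K^\vee)$ of weight at most $Nd$. It is therefore zero for large $N$.

It follows that $w^*K\otimes Q=0$, and so $w^*K\otimes Y=0$. But the cone of a nilpotent self-map of a nonzero object is nonzero. Applying this $j+1$ times gives $w^*K\otimes Y\neq0$, a contradiction.
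\end{proof}

\begin{lemma}\label{lem:steenrod}
Suppose that $\sum_{i=1}^gu_iu_i'+b(u_0)=0$ in $H^2(H)$, where all the $u_i$ and $u_i'$ lie in $H^1(H)$. Then the same relation holds for the classes $Fu_i$ and $Fu_i'$. Moreover, for all $j\geq0$,
\begin{equation}\label{eq:relation}
\sum_{i=1}^g\Big(b(u_i)^{p^j}\,b(F^ju_i')-b(u_i')^{p^j}\,b(F^ju_i)\Big)=0.
\end{equation}
\end{lemma}

\begin{proof}
Let $p$ be odd. For $u\in H^1(H)$ we have
\[
P^0u=Fu,\qquad\beta P^0u=\pm b(u),\qquad P^0b(u)=b(Fu),\qquad P^1b(u)=b(u)^p,
\]
with a sign independent of $u$. The other operations $P^i$ and $\beta P^i$ vanish on $u$ and $b(u)$, and the Cartan formula holds. Applying $P^0$ gives the first claim. The case $j=0$ of \eqref{eq:relation} is trivial. For $j\geq1$, apply $\beta P^0$ and then $P^1,P^p,\dots,P^{p^{j-2}}$ to obtain
\[
\sum_i\Big(b(u_i)^{p^{j-1}}F^ju_i'-b(u_i')^{p^{j-1}}F^ju_i\Big)=0.
\]
Applying $\beta P^{p^{j-1}}$ gives \eqref{eq:relation}.

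For $p=2$ we have $Sq^0u=Fu$ and $Sq^1u=u^2$. Again $Sq^0$ gives the first claim. Applying $Sq^1,Sq^2,\dots,Sq^{2^{j-1}}$ gives $\sum_i(u_i^{2^j}F^ju_i'+u_i'^{\,2^j}F^ju_i)=0$, whose square is \eqref{eq:relation}.
\end{proof}

\subsection{Shrinking the Group}

The next proposition allows us to pass to a smaller subgroup until the group has exponent $p$.

\begin{proposition}\label{prop:shrink}
Let $H\to J$ be a homomorphism to a smooth unipotent algebraic group over $\Omega$, and let $Q\neq0$ be a ring in $\cD(H)$. Suppose that $J$ does not embed in a power of $\Ga$. Then there are an algebraically closed extension $\Omega'$ of $\Omega$ and a nonzero homomorphism $w\colon J_{\Omega'}\to\Ga$ such that $Q$ has nonzero restriction to the kernel of $H_{\Omega'}\to\Ga$.
\end{proposition}

\begin{proof}
Let $K\neq1$ be the intersection of the kernels of all homomorphisms $J\to\Ga$. Then $H^1(J/K)=H^1(J)$, while $H^1(K)^{J/K}\neq0$ by unipotence. The five-term exact sequence gives a nonzero class $z\in H^2(J/K)$ which vanishes on $J$. The group $J/K$ is a smooth subgroup of a power of $\Ga$, so it is a product of copies of $\Ga$ and $\Z/p$. Hence $H^2(J/K)/b(H^1)=\Lambda^2H^1$. By the normal form for alternating tensors, we can write
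\[
z=\sum_{i=1}^gu_iu_i'+b(u_0)
\]
with $u_1,u_1',\dots,u_g,u_g'$ linearly independent.

If $g=0$, then $u_0\neq0$, and $b(F^ju_0)=0$ on $J$ for all $j$ by Lemma~\ref{lem:steenrod}. So Lemma~\ref{lem:kernel} applies with $w=u_0$ and $Y=Q$. If $g\geq1$ and every $b(F^su_1)$ acts nilpotently on $Q$, it applies with $w=u_1$.

Otherwise $Q[b(F^su_1)^{-1}]\neq0$ for some $s$. Since $J$ is reduced and $\Omega$ is perfect, $F$ preserves linear independence in $H^1(J)$. By Lemma~\ref{lem:steenrod}, we may therefore assume that $s=0$. The degree zero classes
\[
\lambda_i=b(u_i)/b(u_1),\qquad\lambda_i'=b(u_i')/b(u_1)
\]
act on $Y_0=Q[b(u_1)^{-1}]$.

For any nonzero $\Omega[\lambda]$-module $M$, there is an element $a$ of an algebraically closed extension $\Omega'$ such that $\lambda-a^p$ is not bijective on $M\otimes_\Omega\Omega'$. Indeed, if no $a\in\Omega$ works, then $M$ is a vector space over $\Omega(\lambda)$, and a transcendental $a$ works. We apply this to groups of maps from compact objects, for one class $\lambda_i$ or $\lambda_i'$ at a time. We obtain an extension $\Omega'$ and elements $a_i,a_i'\in\Omega'$ such that the iterated cone
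\[
Y=(Y_0)_{\Omega'}\big/\big(\lambda_i-a_i^p,\ \lambda_i'-a_i'^{\,p}\ :\ 1\le i\le g\big)
\]
is nonzero. Each of the listed elements acts nilpotently on $Y$. In particular $a_1=1$, so
\[
w=\sum_i(a_iu_i'-a_i'u_i)
\]
is nonzero. Divide \eqref{eq:relation} by $b(u_1)^{p^j}$ and use semilinearity. This gives
\[
b(F^jw)=\sum_i\Big((a_i^p-\lambda_i)^{p^j}\,b(F^ju_i')-(a_i'^{\,p}-\lambda_i')^{p^j}\,b(F^ju_i)\Big)
\]
after inverting $b(u_1)$. So every $b(F^jw)$ acts nilpotently on $Y$, and Lemma~\ref{lem:kernel} finishes the proof.
\end{proof}

For a representation $V$ of $\U$, let $V^{(m)}$ be the representation whose matrix coefficients are the $p^m$-th powers of those of $V$.

\begin{thm}\label{thm:infinitesimal}
Let $Q\neq0$ be a ring in $\cD(\U)$, and let $V$ be a finite-dimensional representation of $\U$. There are a field $\Omega$ and a closed subgroup $H\subseteq\U_\Omega$ such that $Q|_H\neq0$ and $H$ acts on $V$ through an infinitesimal quotient. In particular, $H$ acts trivially on $V^{(m)}$ for large $m$.
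\end{thm}

\begin{proof}
Let $\U_r$ be the unipotent algebraic quotient of $\U$ with coordinates $a_1,\dots,a_r$. Choose $r$ such that $V$ is a representation of $\U_r$. Consider pairs $(\Omega,H)$ with $\Omega$ algebraically closed, $H\subseteq\U_\Omega$ closed, and $Q|_H\neq0$. The pair $(\overline\F_p,\U)$ is one of them. Choose a pair for which the image $H'$ of $H$ in $\U_{pr}$ has minimal dimension, and then the minimal number of components.

The image $J$ of $H'$ under a high power of the Frobenius of $\U_{pr}$ is smooth, and $H'\to J$ is a universal homeomorphism. The kernel of a nonzero homomorphism $J_{\Omega'}\to\Ga$ has smaller dimension than $J$, or the same dimension and fewer components. By minimality and Proposition~\ref{prop:shrink}, $J$ embeds in a power of $\Ga$. Hence $H'(\Omega)\cong J(\Omega)$ is killed by $p$.

View the elements of $\U(\Omega)$ as twisted power series in the Frobenius $\phi$. If $y=a\phi^i+\cdots$ with $a\neq0$, then $(1+y)^p=1+y^p$, and $y^p$ has a nonzero leading term of degree $pi$. So an element of $\U_{pr}(\Omega)$ killed by $p$ has trivial image in $\U_r(\Omega)$. The image of $H$ in $\U_r$ therefore has a single point, which means that it is infinitesimal.
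\end{proof}

\section{The Nilpotence Theorem}\label{sec:proof}

We now assemble the pieces. We first treat torsion normed spectra over $\cO$, and then reduce the general case to that one.

\subsection{Torsion Normed Spectra}

To reach positive characteristic we use the comparison of Wilson and {\O}stv{\ae}r. Write $(-)^\wedge_H$ for nilpotent completion at mod $p$ motivic cohomology.

\begin{thm}[\cite{WO,HKO}]\label{thm:rigidity}
Let $k=\overline\F_q$ with $q\neq p$, and let $Z$ be a finite cellular spectrum over $W(k)$. The maps
\[
\pi_{*,*}Z^\wedge_H\to\pi_{*,*}(Z_\C)^\wedge_H\qquad\text{and}\qquad\pi_{*,*}(Z_k)^\wedge_p\to\pi_{*,*}(Z_k)^\wedge_H
\]
are isomorphisms.
\end{thm}

The references prove this for the sphere, and both statements pass to the thick subcategory generated by the $T^j$.

\begin{proposition}\label{prop:torsion}
Let $E$ be a normed spectrum over $\cO$, and let $k$ be the residue field of $\cO$. Suppose that $\MGL\wedge E=0$, and that $c=0$ in $\pi_{0,0}E$ for some $c\geq1$. Then $(E_k)_{(p)}=0$.
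\end{proposition}

\begin{proof}
The spectrum $\MGL$ is a filtered colimit of pointed Thom spectra over Grassmannians. These are pure, by the Schubert decomposition. By compactness, the point of one of them, say $X$, vanishes in $E$.

Let $R'=(E_{(p)})^{\mathrm{cell}}$ and $R=R'_\C$. Then $R$ is a cellular ring spectrum in which a power of $p$ is zero, and $\MGL\wedge R=0$. By Proposition~\ref{prop:Zvanishes}, the point of $Z_m(X)$ vanishes in $R$ for all $m$. By Corollary~\ref{cor:Dvanishes}, there is an $a$ such that the point of $D_{a,i}$ vanishes in $R$ for all $i$. Here we use that these pointed spectra are cellular and compatible with base change.

We claim that $Q=\overline{\omega R}$ is zero. Let $V=\F_p\otimes_L\MGL_{2*,*}X_\C$, and let $x\in V$ be the class of the point. It is nonzero, because the map $\MGL_{2*,*}X_\C\to\Gamma\to L$ sends the point to $1$. By Theorem~\ref{thm:frobenius}, the comodule $\MGL_{2*,*}Z_m(X_\C)$ is finite free over $L/p$, so it lies in $\cA^c$. Its image in $\cD(\U)$ is $V^{(m)}$, pointed by the nonzero vector $x^{(m)}$. By Lemma~\ref{lem:principle}, the map
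\[
x^{(m)}\otimes1\colon\one\to V^{(m)}\otimes Q
\]
is null for every $m\geq1$. Suppose that $Q\neq0$, and choose $H$ as in Theorem~\ref{thm:infinitesimal}. For large $m$, the group $H$ acts trivially on $V^{(m)}$, so $x^{(m)}$ is a split injection of $H$-representations. Then the unit of $Q|_H$ is null. This contradiction proves the claim.

Proposition~\ref{prop:finite} now gives $\omega R=0$. The Betti realization of $R$ is a ring spectrum with no $\MU$-homology, so it is zero by \cite{DHS}. By Theorem~\ref{thm:omega}(b) we have $R/p=0$, and so $R=0$.

It remains to show that $R'_k=0$, since $(E_k)_{(p)}$ is an algebra over this ring. If $\cO=\C$ we are done. Otherwise, write $R'$ as a filtered colimit of pointed finite cellular spectra. The point of one of them, say $Z$, is null over $\C$. By Theorem~\ref{thm:rigidity} it is null in $Z^\wedge_H$, hence in $(Z_k)^\wedge_H$, and hence in $(Z_k)^\wedge_p$. The ring $R'_k$ is killed by a power of $p$, so it is $p$-complete. Its unit thus factors through $(Z_k)^\wedge_p$ and is null.
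\end{proof}

\subsection{Arbitrary Bases}

We use norms once more, in their simplest form. If a normed spectrum vanishes on a surjective finite \'etale cover of the base, then $1=\nm(1)=\nm(0)=0$, so it vanishes.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $S_0$ be the spectrum of the localization of $\Z$ in which the primes invertible on $S$ are inverted, and let $\rho\colon S\to S_0$ be the structure map. The spectrum $\rho_*E$ is normed and has the same $\pi_{0,0}$ as $E$. The functor $\rho_*$ preserves colimits and $\MGL$ is cellular, so $\MGL\wedge\rho_*E\simeq\rho_*(\MGL\wedge E)=0$. We may thus assume that $S=S_0$. The residue characteristic of every closed point of $S$ is then invertible in $\pi_{0,0}E$.

Over an algebraically closed field $k$, the rational sphere is $H\Q$, by a theorem of Morel \cite[Sec.~16.2]{CD}. This is an $\MGL$-algebra. Hence $E_k\otimes\Q=0$ at every geometric point of $S$, and some positive integer vanishes in $\pi_{0,0}E_k$.

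The spectrum $E_\C$ is normed by (N3). Applying Proposition~\ref{prop:torsion} at every prime gives $E_\C=0$. By continuity, $E$ vanishes on a nonempty smooth $\Q$-variety, and hence over a number field. Taking a norm, we see that $E$ vanishes over $\Spec\Q$.

Now let $q$ be a closed point of $S$. Put $k=\overline\F_q$ and $W=W(k)$. By Popescu's theorem $W$ is pro-smooth over $S$, so $E_W$ is normed. Its generic fiber is zero, so $\pi_{0,0}E_W=\pi_{0,0}E_k$ by the localization theorem. This ring is killed by a positive integer, which we may take prime to $q$. Applying Proposition~\ref{prop:torsion} at every $p\neq q$ gives $E_k=0$, and so $E_W=0$.

Let $S^h$ be the henselization of $S$ at $q$. By continuity, $E$ vanishes on a smooth $S^h$-scheme with nonempty special fiber. Such a scheme has a point over a surjective finite \'etale cover of $S^h$. Taking a norm, we see that $E$ vanishes over $S^h$. Thus $E$ vanishes on a nonempty open subset of $S$ and at every closed point, and so $E=0$.
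\end{proof}

\subsection{Consequences}\label{sec:consequences}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\Sigma$ be the set of primes which are not invertible on $S$. The main theorem of \cite{BHa} says that, for a normed spectrum $E$ over a Noetherian scheme of finite dimension, $H\Z[\Sigma^{-1}]\wedge E=0$ implies $\MGL[\Sigma^{-1}]\wedge E=0$. The primes in $\Sigma$ act invertibly on $E$, so Theorem~\ref{thm:A} applies.
\end{proof}

\begin{corollary}\label{cor:exotic}
Let $E\neq0$ be a normed spectrum over a quasi-compact, quasi-separated scheme $S$, and suppose that every prime is invertible on $S$ or in $\pi_{0,0}E$. Let $X$ be a spectrum such that $\MGL\wedge X$ is a nonzero free $\MGL$-module. If a graded self-map $v$ of $X\wedge E$ is nilpotent on $\MGL\wedge X\wedge E$, then $v$ is not an equivalence. In particular, no element of $\pi_{*,*}E$ with nilpotent image in $\MGL_{*,*}E$ is a unit.
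\end{corollary}

\begin{proof}
If $v$ is an equivalence, then $\MGL\wedge X\wedge E=0$. A shift of $\MGL\wedge E$ is a summand of this spectrum, so $E=0$ by Theorem~\ref{thm:A}.
\end{proof}

\end{document}
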